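\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\ud}{\,\mathrm{d}}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title{Endpoint estimates with arbitrary weights on product spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B25, 42B20}
\keywords{Strong maximal function, endpoint estimates, Fefferman--Stein inequality, multi-parameter analysis, bilinear paraproducts}

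\begin{document}

\begin{abstract}
We prove the endpoint Fefferman--Stein inequality for the strong maximal function, for every weight and in any number of parameters. In $n$ parameters this is the weak type $L(\log L)^{n-1}$ estimate with the strong maximal function of the weight on the right-hand side, and with a dimensional constant. The estimate was known for strong $A_\infty$ weights, with a constant depending on the weight. We then prove it for the dyadic product square function and, in bilinear form, for all bi-parameter full paraproducts. In place of a covering lemma we use an energy on rectangles that does not depend on the weight and is additive along any ordering of the rectangles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Endpoint estimates in various settings}
\subsubsection*{One-parameter theory}
A weight is a non-negative locally integrable function. Fefferman and Stein \cite{FS} showed that the Hardy--Littlewood maximal operator $M_c$, taken over cubes, satisfies
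\begin{equation}\label{eq:FS}
w(\{M_c f>\lambda\})\lesssim \int \frac{|f|}{\lambda}\, M_c w
\end{equation}
for every weight $w$. This inequality underlies the vector-valued maximal theorem and the class $A_1$. No condition on $w$ is needed because the Vitali lemma covers the whole level set.

\subsubsection*{Multi-parameter theory}
Let $\R^d=\R^{d_1}\times\dots\times\R^{d_n}$ with $n\ge2$. A rectangle is a product of $n$ cubes with sides parallel to the axes, and the strong maximal function is
$$
Mf(x)=\sup_{R\ni x}\frac1{|R|}\int_R|f|.
$$
It is not of weak type $(1,1)$. The optimal substitute, due to Jessen--Marcinkiewicz--Zygmund \cite{JMZ}, is
$$
|\{Mf>\lambda\}|\lesssim\int\Phi\Big(\frac{|f|}{\lambda}\Big),\qquad \Phi(s):=s\log^{n-1}(e+s).
$$
C\'ordoba--Fefferman \cite{CF} gave a geometric proof. Their selected rectangles capture only a fixed proportion of the Lebesgue measure of the level set, and a general weight may live entirely on the remainder. Sparse domination is not available either, by Barron--Conde-Alonso--Ou--Rey \cite{BCOR}.

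\subsubsection*{Weighted multi-parameter theory}
The weighted theory of product spaces has therefore been built mainly for strong Muckenhoupt weights. For bilinear singular integrals see Li--Martikainen--Vuorinen \cite{LMV1,LMV2} and Airta--Li--Martikainen--Vuorinen \cite{ALMV}. Even within these classes, one-parameter statements can fail. Lerner \cite{Le} recently disproved the linear $A_2$ bound for $M$; for upper bounds see Ombrosi--Rey \cite{OR}.

For strong $A_\infty$ weights, the $L^p$ version of \eqref{eq:FS} for $M$ is due to Lin \cite{Lin} and P\'erez \cite{Pe}. The endpoint version is due to Mitsis \cite{Mi} in the plane and to Luque--Parissis \cite{LP} in all dimensions. The constants in these results depend on the weight. The question of removing the $A_\infty$ assumption is recorded in \cite[Problem 1.1]{ST}. For general weights, Saito--Tanaka \cite{ST} proved the planar endpoint estimate with the larger weight $M(M_cw)$ on the right. Tanaka \cite{Ta} obtained estimates with compositions of maximal operators in higher dimensions, and left the endpoint open there even for such compositions.

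\subsection{The strong maximal function}
Our main result is that the endpoint inequality holds with no assumption on the weight and no loss in the logarithm.

\begin{thm}\label{thm:main}
For every weight $w$, every measurable $f$ and every $\lambda>0$ we have
$$
w(\{Mf>\lambda\})\le C\int_{\R^d}\Phi\Big(\frac{|f|}{\lambda}\Big)Mw,
$$
where $C$ depends only on $d_1,\dots,d_n$.
\end{thm}

The power $n-1$ of the logarithm is optimal already for $w=1$. Write $[w]_{A_1}=\|Mw/w\|_{L^\infty}$.

\begin{cor}\label{cor:Lp}
For every weight $w$ and $1<p<\infty$ we have
$$
\|Mf\|_{L^p(w)}\le C(p')^n\|f\|_{L^p(Mw)}.
$$
If $[w]_{A_1}<\infty$, then $\|M\|_{L^p(w)\to L^p(w)}\le C(p')^n[w]_{A_1}^{1/p}$ and
$$
w(\{Mf>\lambda\})\le C[w]_{A_1}\int\Phi(|f|/\lambda)\,w.
$$
Both powers of $[w]_{A_1}$ are optimal.
\end{cor}

The endpoint is the stronger statement. Extrapolation from the $L^p$ bounds, even with the optimal growth $(p')^n$, gives one logarithm too many.

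\subsection{Square functions and bilinear paraproducts}
Let $\calD$ be a product of dyadic grids, with product martingale differences $\Delta_R$, and put $S_\calD f=(\sum_{R\in\calD}|\Delta_Rf|^2)^{1/2}$.

\begin{thm}\label{thm:square}
Theorem \ref{thm:main} holds for locally integrable $f$ with $S_\calD f$ in place of $Mf$.
\end{thm}

The representation theorem of \cite{LMV1} writes a bilinear bi-parameter Calder\'on--Zygmund operator in terms of shifts, partial paraproducts and full paraproducts. The full paraproducts are the model operators that were left without weighted bounds there. Their nine forms are recalled in Section \ref{ss:para}.

\begin{thm}\label{thm:para}
Let $n=2$, and let $\Pi_b$ be a bilinear full paraproduct whose symbol has dyadic product BMO norm at most one. For every weight $w$, all bounded compactly supported $f_1,f_2$ and all $\lambda_1,\lambda_2>0$ we have
$$
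w(\{|\Pi_b(f_1,f_2)|>\lambda_1\lambda_2\})\le C\sum_{i=1}^2\int_{\R^d}\Phi\Big(\frac{|f_i|}{\lambda_i}\Big)Mw.
$$
\end{thm}

Unweighted $L\log L$ estimates for multiplier paraproducts on tori were proved by Workman \cite{Wo}. Bilinearity matters in Theorem \ref{thm:para}, since the analogue of \eqref{eq:FS} fails for the Hilbert transform by Reguera--Thiele \cite{RT}. We do not treat shifts or partial paraproducts, so we do not obtain the estimate for general Calder\'on--Zygmund operators.

\subsection{Methodology}
We do not select rectangles. We order them all, and assign to $R_t$ the set $N_t=R_t\setminus\bigcup_{s<t}R_s$. Parseval's identity bounds $w(N_t)\av{f}_{R_t}$ by a sum over those subrectangles of $R_t$ that meet $N_t$. A given rectangle occurs in this way for at most one $t$.

Where $Mw$ is bounded, we dominate this sum by an energy that depends only on $f$. The weight can then even change with $t$; see Proposition \ref{prop:seq}. This allows us to slice in one variable, averaging the weight over a different interval for each rectangle. The slicing saves the last logarithm.

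Several ingredients come from earlier work. Ordering by one side and slicing is the method of \cite{CF}. Lemma \ref{lem:energy} is a local $L^p$ form of Merryfield's inequality \cite{Me}; for the martingale setting see Brossard \cite{Br} and Rey \cite{Re}. Lemma \ref{lem:Sol} is a dyadic Solyanik estimate, as in Hagelstein--Parissis \cite{HP}. An inclusion--exclusion formula related to Lemma \ref{lem:Parseval}, and weighted square function estimates like Lemma \ref{lem:W}, appear in Martikainen's recent proof of the Zygmund conjecture \cite{Ma}, which concerns Lebesgue measure.

Section \ref{sec:def} sets up a finite model, and Section \ref{sec:energy} contains the energy estimates. The key estimates for ordered families are in Section \ref{sec:ordered}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:square} and \ref{thm:para} in Section \ref{sec:model}.

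\section{Basic definitions and results}\label{sec:def}

\subsection{Basic notation}
Constants implied by $\lesssim$ depend only on the dimensions and on the number of parameters. In particular, they never depend on $p$ or on a weight. We write $\av f_R=|R|^{-1}\int_Rf$. The function $\Phi$ is convex and increasing, and $\Phi(2s)\lesssim\Phi(s)$.

\subsection{The finite model}
Let $X=X_1\times\dots\times X_m$, where each $X_i$ is a finite set with counting measure and a binary tree of subsets called \emph{intervals}. Thus $X_i$ is an interval, and every interval $I$ with $|I|>1$ splits into two intervals $I_+,I_-$ of equal size. Singletons are intervals. A \emph{box} is a product of intervals, and it is \emph{proper} if none of its sides is a singleton. Functions on $X$ are real-valued.

Let $r_I=1_{I_+}-1_{I_-}$ if $|I|>1$, and $r_I=1_I$ if $|I|=1$. For a box $S=S_1\times\dots\times S_m$ put
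$$
D_Sf=\av{f\,r_{S_1}\otimes\dots\otimes r_{S_m}}_S .
$$
So $D_S$ takes a difference along each side that is not a singleton, and evaluates along the others. For $m=1$ we have $\av f_{I_\pm}=\av f_I\pm D_If$. The operations $D_I$ and $\av{\cdot}_I$ may also be applied in some of the variables only. \emph{Sums over $S$ include the non-proper boxes unless stated otherwise.}

Let $M_X$ be the maximal operator over boxes. By Doob's inequality in each variable, $\|M_X\|_{L^2\to L^2}\le2^m$. Hence
\begin{equation}\label{eq:halo}
|\{M_X1_E\ge\tau\}|\le4^m\tau^{-2}|E|.
\end{equation}

\begin{lem}\label{lem:Parseval}
For every box $R$ we have
$$
|R|\,|\av u_R\av f_R|\le\sum_{S\subset R}|S|\,|D_Su|\,|D_Sf|.
$$
\end{lem}
\begin{proof}
For $m=1$, Parseval's identity on $R$ reads
$$
|R|\av u_R\av f_R=\sum_{S\subset R}\epsilon_S|S|\,D_Su\,D_Sf,
$$
where $\epsilon_S=1$ for singletons and $\epsilon_S=-1$ otherwise. Taking tensor products gives the same identity for every $m$, with $\epsilon_S=\prod_i\epsilon_{S_i}$.
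\end{proof}

\begin{lem}\label{lem:Sol}
Let $0<\eta<1$, and let $B$ be a union of boxes $S$ with $\av{1_E}_S<\eta$. Then $|E\cap B|\le m\eta^{1/m}|B|$.
\end{lem}
\begin{proof}
Put $\delta=\eta^{1/m}$ and $H_0=B\setminus E$. A segment in direction $i$ is a box whose sides other than the $i$th are singletons. Let $H_i$ be the union of the segments in direction $i$ on which $H_{i-1}$ has density at least $1-\delta$. The maximal such segments are disjoint, so $|H_i|\le(1-\delta)^{-1}|H_{i-1}|$.

Let $S$ be one of the boxes forming $B$. Let $Z_i$ be the set of $z\in S_{i+1}\times\dots\times S_m$ for which $S_1\times\dots\times S_i\times\{z\}\not\subset H_i$, and let $\zeta_i$ be its relative measure. Then $Z_0=S\cap E$, so $\zeta_0<\delta^m$. If $Z_{i-1}$ has density at most $\delta$ in $S_i\times\{z\}$, then $z\notin Z_i$ by the definition of $H_i$. Thus $\zeta_i\le\zeta_{i-1}/\delta$. It follows that $\zeta_m<1$, which means that $S\subset H_m$.

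Therefore $|B\setminus E|\ge(1-\delta)^m|B|\ge(1-m\delta)|B|$.
\end{proof}

\subsection{Passing to the finite model}\label{ss:finite}
Consider finitely many rectangles of $\calD$, with side lengths in $(2^{-N},2^N]$. They lie in disjoint products $Q_1\times\dots\times Q_n$ of dyadic cubes of side length $2^N$, and these can be treated separately.

Let the points of $X_i$ be the dyadic subcubes of $Q_i$ of side length $2^{-N}$. Split each larger dyadic cube into its children by $d_i$ successive halvings of the set of children. If a cancellative Haar function has been prescribed on the cube, let its sign determine the first halving. The given rectangles become proper boxes. Every box lies in a dyadic rectangle of at most $2^d$ times its measure.

We replace each function by its averages over the cells corresponding to the points of $X$. This preserves integrals over unions of boxes, and the prescribed Haar coefficients. By convexity it does not increase the integral of $\Phi(|f|)$ over any cell. Finally, $M_Xw\le2^dMw$ at every point of each cell.

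\section{Energy estimates}\label{sec:energy}
For non-negative numbers $B_J$ indexed by the intervals of one tree, telescoping gives
\begin{equation}\label{eq:tel}
\sum_{J\subset J_0,\ |J|>1}|J|\Big(\frac{B_{J_+}+B_{J_-}}2-B_J\Big)\le\sum_{x\in J_0}B_{\{x\}}.
\end{equation}
Below, a quotient whose numerator and denominator both vanish is zero.

\subsection{Weighted square functions}
\begin{lem}\label{lem:W}
Let $1<p<2$ and $\sigma\ge0$, and let $g$ vanish where $\sigma$ does. Then
\begin{equation}\label{eq:Wp}
\sum_S|S|\,|D_Sg|^2\av\sigma_S^{p-2}\le(4p')^m\int g^2\sigma^{p-2}.
\end{equation}
For every $g$ we also have
\begin{equation}\label{eq:Wlog}
\sum_{S\ \mathrm{proper}}|S|\frac{|D_Sg|^2}{1+\av{|g|}_S}\lesssim\int|g|\log^m(e+|g|).
\end{equation}
\end{lem}
\begin{proof}
First let $m=1$. Let $\phi>0$ satisfy $\phi'>0>\phi''$ on $(0,\infty)$, and put $\kappa=-\phi\phi''/(\phi')^2$. Let $\psi$ be increasing, with $\psi(2s)\le2\psi(s)$ and $\psi\ge(\frac12+\frac1\kappa)\phi$. The second derivative of $(g,\sigma)\mapsto g^2/\phi(\sigma)$ in the direction $(\alpha,\beta)$ equals
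$$
\frac{2(\alpha-\xi)^2+\kappa\xi^2}{\phi}\ge\frac{2\kappa}{2+\kappa}\,\frac{\alpha^2}{\phi}\ge\frac{\alpha^2}{\psi},\qquad \xi=\frac{g\beta\phi'}{\phi}.
$$
Take $B_J=\av g_J^2/\phi(\av\sigma_J)$ in \eqref{eq:tel}. Since $\av\sigma_{J_\pm}\le2\av\sigma_J$, Taylor's formula gives
\begin{equation}\label{eq:W1}
\sum_{|J|>1}|J|\frac{|D_Jg|^2}{\psi(\av\sigma_J)}\le4\int\frac{g^2}{\phi(\sigma)}.
\end{equation}
If $\sigma$ has zeros, apply this to $\sigma+\varepsilon$ and let $\varepsilon\to0$.

For $\phi(s)=s^{2-p}$ we have $\kappa=(p-1)/(2-p)$, and we may take $\psi=\phi/(p-1)$. Adding the singletons gives \eqref{eq:Wp} for $m=1$. For general $m$, write $S=I\times J$ with $J\subset X_m$. For fixed $I$, apply the one-variable estimate to $D_Ig$ and $\av\sigma_I$. Then sum over $I$ by induction.

For \eqref{eq:Wlog}, put $A=e^{2m+2}$, $L(s)=\log(A+s)$ and $\phi_a(s)=(A+s)L(s)^{-a}$. For $1\le a\le m$ we have
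$$
0<\phi_a'\le L^{-a},\qquad
-\phi_a''=\frac{a}{(A+s)L^{a+1}}\Big(1-\frac{a+1}{L}\Big)\ge\frac1{2(A+s)L^{a+1}}.
$$
Thus $\kappa\ge1/(2L)$, and \eqref{eq:W1} holds with $\phi=\phi_a$ and $\psi=3\phi_{a-1}$. Apply it with $a=1,\dots,m$ in the successive variables, with $\sigma=|g|$. This bounds the left side of \eqref{eq:Wlog} by a constant times $\int g^2/\phi_m(|g|)$.
\end{proof}

\subsection{A local Merryfield inequality}
The point of the next lemma is that the numbers $\calE(S)$ depend on neither $u$ nor $R$.

\begin{lem}\label{lem:energy}
Let $1<p<2$ and $f\ge0$. There are numbers $\calE(S)\ge0$, indexed by the boxes, with the following properties.
\begin{enumerate}
\item $\calE(S)=0$ if $f$ vanishes on $S$.
\item $\sum_S\calE(S)\le(4p')^m\int f^p$.
\item For every function $u$ and every box $R$,
$$
\sum_{S\subset R}|S|\,|D_Su|^2\av f_S^p\le64^m\sum_{S\subset R}\calE(S)\av u_S^2.
$$
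\end{enumerate}
\end{lem}
\begin{proof}
Let $m=1$, and put $\calE(J)=|J|\,|D_Jf|^2\av f_J^{p-2}$. Then (1) is clear, and (2) is \eqref{eq:Wp}. For any numbers $c_J\ge0$, the quantity $B_J=\av u_J^2c_J$ satisfies
\begin{equation}\label{eq:product}
\frac{B_{J_+}+B_{J_-}}2=\big(\av u_J^2+|D_Ju|^2\big)\frac{c_{J_+}+c_{J_-}}2+\av u_JD_Ju\,(c_{J_+}-c_{J_-}).
\end{equation}
Take $c_J=\av f_J^p$. Then $c_{J_+}+c_{J_-}\ge2c_J$ by convexity. Since $|D_Jf|\le\av f_J$, we also have $|c_{J_+}-c_{J_-}|\le8\av f_J^{p-1}|D_Jf|$. Hence
$$
\frac{B_{J_+}+B_{J_-}}2-B_J\ge\frac12|D_Ju|^2\av f_J^p-32\av u_J^2|D_Jf|^2\av f_J^{p-2}.
$$
Now (3) follows from \eqref{eq:tel}, because $B_{\{x\}}=\calE(\{x\})u(x)^2$.

Let $m>1$, and write $S=I\times J$ with $J\subset X_m$. Define a function of the first $m-1$ variables by
$$
g_J=\big(|D_Jf|^2\av f_J^{p-2}\big)^{1/p}.
$$
Let $\calE_J$ be the numbers given by the inductive hypothesis for $g_J$, and put $\calE(I\times J)=|J|\calE_J(I)$. Property (1) is immediate. Property (2) follows because $\sum_J|J|\int g_J^p\le4p'\int f^p$ by \eqref{eq:Wp}.

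Since $|D_Jf|=g_J^{p/2}\av f_J^{1-p/2}$, H\"older's inequality gives
$$
|\av{D_Jf}_I|^2\av f_{I\times J}^{p-2}\le\av{g_J}_I^p.
$$
Let $R=I_0\times J_0$. For each $I$, apply the one-variable case to $D_Iu$ and $\av f_I$. This gives
$$
\sum_{S\subset R}|S|\,|D_Su|^2\av f_S^p\le64\sum_{J\subset J_0}|J|\sum_{I\subset I_0}|I|\,|D_I\av u_J|^2\av{g_J}_I^p.
$$
The inductive hypothesis, applied to the function $\av u_J$, now gives (3).
\end{proof}

\section{Estimates for ordered families of boxes}\label{sec:ordered}
Given a finite sequence of boxes $R_1,R_2,\dots$, with repetitions allowed, we write
$$
N_t=R_t\setminus\bigcup_{s<t}R_s.
$$

\subsection{Sequences of weights}
In the following proposition the order of the boxes is arbitrary, and the functions $u_t$ need not be related to each other.

\begin{prop}\label{prop:seq}
Let $F\subset X=X_1\times\dots\times X_m$. Suppose that $u_t\ge0$ is supported in $N_t$, and that $\av{u_t}_S\le1$ for every box $S$ meeting $F$. Then for all $E\subset F$ and $0<\tau\le1$ we have
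$$
\Sigma(E,\tau):=\sum_{t:\ \av{1_E}_{R_t}\ge\tau}\av{1_E}_{R_t}\int u_t\lesssim\log^m(2/\tau)\,|E|.
$$
\end{prop}
\begin{proof}
Let $K$ be the best constant in this inequality for the given boxes and functions. It is finite since $X$ and the sequence are finite. Fix $E$ and $\tau$. Let $\calT$ be the set of indices occurring in $\Sigma(E,\tau)$, and put $U=\bigcup_{t\in\calT}R_t$ and $v_S=\av{1_E}_S$.

\emph{Removing the low density part.}
Let $\eta=(\tau^2/(m8^{m+1}))^m$, and let $B$ be the union of all boxes $S\subset U$ with $v_S<\eta$. Put $E'=E\setminus B$ and $E''=E\cap B$. By Lemma \ref{lem:Sol} and \eqref{eq:halo},
$$
|E''|\le m\eta^{1/m}|U|\le2^{-m-3}|E|.
$$
If $t\in\calT$, then either $\av{1_{E''}}_{R_t}\ge\tau/2$ or $\av{1_{E''}}_{R_t}\le v_{R_t}/2$. Since $\log(4/\tau)\le2\log(2/\tau)$, this gives
\begin{equation}\label{eq:low}
\begin{split}
\sum_{t\in\calT}\av{1_{E''}}_{R_t}\int u_t&\le\Sigma(E'',\tau/2)+\tfrac12\Sigma(E,\tau)\\
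&\le\tfrac18K\log^m(2/\tau)|E|+\tfrac12\Sigma(E,\tau).
\end{split}
\end{equation}

\emph{The main part.}
Put $p=1+1/\log(1/\eta)$. Then $1<p<2$, $\eta^{p-1}=1/e$ and $p'\lesssim\log(2/\tau)$. Let $\calE$ be given by Lemma \ref{lem:energy} for $f=1_E$.

Let $t\in\calT$ and $S\subset R_t$. If $D_S1_{E'}\ne0$, then $S$ meets $E'$, so $S\not\subset B$ and $v_S\ge\eta$. Hence in every case
$$
|D_Su_t|\,|D_S1_{E'}|\le\frac e2\big(|D_Su_t|^2v_S^p+|D_S1_{E'}|^2v_S^{p-2}\big).
$$
Both $D_Su_t$ and $\av{u_t}_S$ vanish unless $S$ meets $N_t$. Moreover, $\calE(S)\neq0$ implies that $S$ meets $F$, and then $\av{u_t}_S\le1$. Lemmas \ref{lem:Parseval} and \ref{lem:energy} therefore give
\begin{equation}\label{eq:local}
\av{1_{E'}}_{R_t}\int u_t\lesssim\sum_{\substack{S\subset R_t\\ S\cap N_t\ne\emptyset}}\big(\calE(S)+|S|\,|D_S1_{E'}|^2v_S^{p-2}\big).
\end{equation}

The summand on the right does not depend on $t$. Each box $S$ occurs for at most one $t$, since $S\subset R_s$ implies $S\cap N_t=\emptyset$ for all $t>s$. Summing \eqref{eq:local}, and using Lemma \ref{lem:energy}(2) and \eqref{eq:Wp}, we obtain
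$$
\sum_{t\in\calT}\av{1_{E'}}_{R_t}\int u_t\lesssim(p')^m|E|\lesssim\log^m(2/\tau)|E|.
$$
Together with \eqref{eq:low}, this shows that $\Sigma(E,\tau)\le(C+K/4)\log^m(2/\tau)|E|$, where $C$ depends only on $m$. Hence $K\le C+K/4$.
\end{proof}

\subsection{Slicing}
For a single weight, a suitable ordering saves one logarithm.

\begin{prop}\label{prop:slice}
Let $X=X_1\times\dots\times X_n$ and $w\ge0$. Let $R_t=I_t\times J_t$, where $J_t\subset X_n$ and $|J_1|\ge|J_2|\ge\cdots$. If $M_Xw\le\Lambda$ on $E$, then for $0<\tau\le1$ we have
$$
\sum_{t:\ \av{1_E}_{R_t}\ge\tau}\av{1_E}_{R_t}\,w(N_t)\lesssim\Lambda\log^{n-1}(2/\tau)\,|E|.
$$
\end{prop}
\begin{proof}
If $s<t$, then $J_s$ either contains $J_t$ or is disjoint from it. Thus $N_t=N_t'\times J_t$, where for every $y\in J_t$,
$$
N_t'=I_t\setminus\bigcup_{s<t,\ y\in J_s}I_s.
$$
Put $u_t=1_{N_t'}\av w_{J_t}$, so that $w(N_t)=|J_t|\int u_t$. Let $E_y=\{x:(x,y)\in E\}$. If $y\in J_t$ and the box $I$ meets $E_y$, then
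$$
\av{u_t}_I\le\av w_{I\times J_t}\le\Lambda.
$$
So for each $y$, Proposition \ref{prop:seq} applies with $m=n-1$ and $F=E_y$ to the boxes $I_t$ and the functions $u_t/\Lambda$, where $t$ runs over the indices with $y\in J_t$.

The number $\av{1_E}_{R_t}$ is the average of $\av{1_{E_y}}_{I_t}$ over $y\in J_t$. If it is at least $\tau$, then the slices with $\av{1_{E_y}}_{I_t}<\tau/2$ contribute at most half of it. The sum to be estimated is therefore at most
$$
2\sum_y\sum_{\substack{t:\ y\in J_t\\ \av{1_{E_y}}_{I_t}\ge\tau/2}}\av{1_{E_y}}_{I_t}\int u_t\lesssim\Lambda\log^{n-1}(4/\tau)\sum_y|E_y|. \qedhere
$$
\end{proof}

\section{The endpoint inequality}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\lambda=1$ and that $f\ge0$ is bounded. By the one-third trick, $M$ is dominated by a constant times the maximum of finitely many dyadic strong maximal operators. By monotone convergence and Section \ref{ss:finite}, it is enough to prove the following statement in the finite model. If $\av f_{R_t}>1$ for all $t$, then
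\begin{equation}\label{eq:goal}
w\Big(\bigcup_tR_t\Big)\lesssim\int\Phi(f)\,M_Xw.
\end{equation}
Order the boxes as in Proposition \ref{prop:slice}. The left side equals $\sum_tw(N_t)$. We may assume that $w\not\equiv0$, so that $M_Xw>0$ everywhere. Put $F_l=\{M_Xw\le2^l\}$ for $l\in\Z$.

\emph{The level of a box.}
Let $k(t)$ be the largest integer $k$ such that
\begin{equation}\label{eq:level}
\av{1_{F_{k-i}}}_{R_t}\le2^{-i/2}\qquad\text{for all }i\ge1.
\end{equation}
It exists because \eqref{eq:level} holds for all small $k$ and fails for all large $k$. We claim that if $k(t)=k$ for all $t$ in a set $\calT$, then
\begin{equation}\label{eq:pack}
\sum_{t\in\calT}w(N_t)\lesssim2^k|O|,\qquad O=\bigcup_{t\in\calT}R_t.
\end{equation}
Indeed, by maximality, each $t\in\calT$ satisfies $\av{1_{F_{k+1-i}}}_{R_t}>2^{-i/2}$ for some $i\ge1$. Apply Proposition \ref{prop:slice} with $E=O\cap F_{k+1-i}$ and $\tau=2^{-i/2}$. It shows that the indices corresponding to a given $i$ contribute $\lesssim2^{k-i/2}i^{n-1}|O|$. Summing over $i$ proves \eqref{eq:pack}.

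\emph{Decomposition of $f$.}
For $j\ge1$ and $l,i\in\Z$ put
$$
E_{j,l}=\{2^{j-2}<f\le2^{j-1}\}\cap(F_l\setminus F_{l-1}),\qquad \tau_{j,i}=\frac{4^{-j}}{8(1+|i|)^2},
$$
and write $v_t^{j,l}=\av{1_{E_{j,l}}}_{R_t}$. Since $\av f_{R_t}>1$, we have $\sum_{j,l}2^jv_t^{j,l}>1$. On the other hand, $\sum_{j,i}2^j\tau_{j,i}\le1/2$. Hence
$$
\sum_tw(N_t)\le2\sum_{j,l}2^j\Sigma_{j,l},\qquad
\Sigma_{j,l}:=\sum_{t:\ v_t^{j,l}\ge\tau_{j,l-k(t)}}v_t^{j,l}\,w(N_t).
$$
On $E_{j,l}$ we have $2^jj^{n-1}2^l\lesssim\Phi(f)M_Xw$. So \eqref{eq:goal} will follow from
\begin{equation}\label{eq:jl}
\Sigma_{j,l}\lesssim2^lj^{n-1}|E_{j,l}|.
\end{equation}

\emph{Summation over the levels.}
Fix $j$ and $l$, and sort the terms of $\Sigma_{j,l}$ according to $i=l-k(t)$. If a term has $i<0$, then \eqref{eq:level} gives
$$
\tau_{j,i}\le v_t^{j,l}\le2^{-|i|/2}.
$$
This forces $|i|\le C_1j$ for an absolute integer constant $C_1$, which we take to be at least $10$.

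All the terms with $|i|\le C_1j$ satisfy $v_t^{j,l}\ge\tau_{j,C_1j}$, and $\log(2/\tau_{j,C_1j})\lesssim j$. One application of Proposition \ref{prop:slice} bounds their sum by a constant times $2^lj^{n-1}|E_{j,l}|$.

Finally, fix $i>C_1j$. The corresponding boxes have level $l-i$, and by \eqref{eq:halo} their union has measure $\lesssim\tau_{j,i}^{-2}|E_{j,l}|$. By \eqref{eq:pack}, these terms contribute
$$
\lesssim2^{l-i}16^j(1+i)^4|E_{j,l}|.
$$
The sum of this over $i>10j$ is $\lesssim2^l|E_{j,l}|$. This proves \eqref{eq:jl}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
The set $\{Mf>\lambda\}$ is contained in $\{M(f1_{\{|f|>\lambda/2\}})>\lambda/2\}$. Integrating the estimate of Theorem \ref{thm:main} gives
$$
\int(Mf)^pw\lesssim p2^p\int_1^\infty\frac{\Phi(s)}{s^{p+1}}\ud s\int|f|^pMw\lesssim2^p(p')^n\int|f|^pMw.
$$
The $A_1$ estimates follow from $Mw\le[w]_{A_1}w$.

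For optimality, take $w(x)=|x_1|^{\varepsilon-d_1}$ with $0<\varepsilon<1/2$, so that $[w]_{A_1}\sim1/\varepsilon$. Let $f$ be the indicator of $\{1/2<|x_1|<1\}\times Q$, where $Q$ is a unit cube in the other variables. Then $\int fw\sim1$, while $Mf\gtrsim1$ on $\{|x_1|<1\}\times Q$. The latter set has $w$-measure comparable to $1/\varepsilon$.
\end{proof}

\section{Estimates for square functions and full paraproducts}\label{sec:model}
We return to $\R^d$. As usual, $h_I$ is an $L^2$ normalised cancellative Haar function on a cube $I$, and $h_R$ is a tensor product of such functions. There are boundedly many choices for each cube, and we treat them one at a time. Complex functions are split into real and imaginary parts where necessary.

\subsection{The good part of a function}
A family $\calF\subset\calD$ is \emph{increasing} if it contains every dyadic rectangle that contains one of its members. For $f\in L^2$ put $P_\calF f=\sum_{R\in\calF}\Delta_Rf$. If $\calF$ is increasing and $R\in\calF$, then
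\begin{equation}\label{eq:same}
\langle P_\calF f,\varphi_R\rangle=\langle f,\varphi_R\rangle
\end{equation}
whenever $\varphi_R$ is a tensor product of cancellative Haar functions and indicators of the sides of $R$. Indeed, $\langle\Delta_Sf,\varphi_R\rangle=0$ unless $S\supset R$.

\begin{lem}\label{lem:good}
If $\calF$ is increasing and $\av{|f|}_R\le2$ for all $R\in\calF$, then $\|P_\calF f\|_{L^2}^2\lesssim\int\Phi(|f|)$.
\end{lem}
\begin{proof}
It suffices to bound $\sum|\langle f,h_R\rangle|^2$ over a finite subfamily of $\calF$, and we pass to the finite model. Let $\mathcal G$ consist of the boxes containing a member of this subfamily. They are proper, and $\av{|f|}_S\le2^{d+1}$ for $S\in\mathcal G$.

Fix a proper box $I$ in the first $n-1$ variables, and put $u=D_If$ and $\sigma=\av{|f|}_I$. Suppose that $\calJ=\{J:I\times J\in\mathcal G\}$ is non-empty. The halves of members of $\calJ$ that are not in $\calJ$ form a partition $\mathcal P$ of $X_n$, and $\av\sigma_P\lesssim1$ for $P\in\mathcal P$. By orthogonality and the Cauchy--Schwarz inequality,
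$$
\sum_{J\in\calJ}|J|\,|D_Ju|^2\le\sum_{P\in\mathcal P}|P|\av u_P^2\lesssim\int_{X_n}\frac{u^2}{1+\sigma}.
$$
Multiply by $|I|$ and sum over $I$. Then apply \eqref{eq:Wlog} with $m=n-1$ at each point of $X_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
We may take $\lambda=1$. By truncation and Fatou's lemma, we may assume that $f$ is bounded with compact support. Let $\Omega=\{Mf>1\}$ and $\calF=\{R\in\calD:R\not\subset\Omega\}$. Theorem \ref{thm:main} controls $w(\Omega)$. If $2^k<\av w_R\le2^{k+1}$, then $R\subset\{Mw>2^k\}$. Hence Lemma \ref{lem:good} gives
\begin{align*}
\int_{\Omega^c}(S_\calD f)^2w&\lesssim\sum_{R\in\calF}\av w_R\|\Delta_Rf\|_{L^2}^2\\
&\lesssim\sum_k2^k\|P_\calF(f1_{\{Mw>2^k\}})\|_{L^2}^2\lesssim\int\Phi(|f|)Mw.
\end{align*}
Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Haar coefficients of a weight}
From now on $n=2$. We use the one-parameter Carleson lemma in the following form, for dyadic cubes or for intervals of the finite model. If $\av{|u|}_I\le\Lambda$ for every $I$ containing a member of $\calJ$, then
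\begin{equation}\label{eq:Carl}
\sum_{J\in\calJ}|\langle u,h_J\rangle|^2c_J^2\lesssim\Lambda^2\int\sup_{J\in\calJ}c_J^21_J.
\end{equation}
To see this, fix $J_0\in\calJ$, and average $u$ over the maximal subcubes $I$ of $J_0$ with $\av{|u|}_I>\Lambda$. The resulting function is $\lesssim\Lambda$ in size on $J_0$, and has the same Haar coefficients on the members of $\calJ$ inside $J_0$. So $\sum_{J\in\calJ,\,J\subset J_0}|\langle u,h_J\rangle|^2\lesssim\Lambda^2|J_0|$. Integrating over the level sets of $c_J^2$ gives \eqref{eq:Carl}.

\begin{lem}\label{lem:Haarw}
Let $|g|\le w$, and let $f\ge0$ vanish where $Mw>\Lambda$. Then
$$
\sum_{R\in\calD}|\langle g,h_R\rangle|^2\min(\av f_R,1)^2\lesssim\Lambda^2\int\Phi(f).
$$
\end{lem}
\begin{proof}
We work in the finite model, where $M_Xw\le2^d\Lambda$ on $\{f>0\}$. Let $\chi(s)=s/(1+s)$, which is comparable to $\min(s,1)$.

First consider one variable. Write $\chi_J=\chi(\av f_J)$ and $\gamma_J=|D_Jf|/(1+\av f_J)\le\chi_J$. A direct computation gives
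$$
|\chi_{J_\pm}-\chi_J|\le\gamma_J,\qquad \tfrac12(\chi_{J_+}+\chi_{J_-})\ge\chi_J-\gamma_J^2.
$$
So $c_J=\chi_J^2$ satisfies
$$
\tfrac12(c_{J_+}+c_{J_-})\ge\max\big(\tfrac12c_J,\ c_J-2\gamma_J^2\big),\qquad |c_{J_+}-c_{J_-}|\le8\gamma_J\chi_J.
$$
By \eqref{eq:product}, the quantity $B_J=\av u_J^2c_J$ satisfies
$$
\tfrac12(B_{J_+}+B_{J_-})-B_J\ge\tfrac14|D_Ju|^2\chi_J^2-66\av u_J^2\gamma_J^2.
$$
Since $\gamma_J=\chi_J$ for singletons, \eqref{eq:tel} yields
$$
\sum_{|J|>1}|J|\,|D_Ju|^2\chi_J^2\lesssim\sum_J|J|\av u_J^2\gamma_J^2.
$$

Apply this in the second variable to $D_Ig$ and $\av f_I$. With $\rho_J=1+\av f_J$, we get
$$
\sum_{S\ \mathrm{proper}}|S|\,|D_Sg|^2\chi(\av f_S)^2\lesssim\sum_J|J|\sum_{|I|>1}|I|\,|D_I\av g_J|^2\Big(\frac{\av{D_Jf}_I}{\av{\rho_J}_I}\Big)^2.
$$
A term on the right vanishes unless $I\times J$ meets $\{f>0\}$. In that case $\av w_{I'\times J}\le2^d\Lambda$ for all $I'\supset I$, so \eqref{eq:Carl} applies to the inner sum. The last quotient is an average of $D_Jf/\rho_J$ with respect to the weight $\rho_J\ge1$. By Doob's inequality for that weight, the inner sum is therefore
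$$
\lesssim\Lambda^2\int_{X_1}\frac{|D_Jf|^2}{\rho_J}.
$$
Now sum over $J$ using \eqref{eq:Wlog} with $m=1$. The singletons contribute at most $\Lambda^2\int f$.
\end{proof}

\subsection{Full paraproducts}\label{ss:para}
For $R=K\times V\in\calD$ write $b_R=\langle b,h_K\otimes h_V\rangle$. A full paraproduct is given by
$$
\langle\Pi_b(f_1,f_2),f_3\rangle=\sum_{R=K\times V}b_R\prod_{i=1}^3\langle f_i,\varphi_K^i\otimes\varphi_V^i\rangle.
$$
Here $\varphi_K^i=h_K$ for one fixed index $i$, and $\varphi_K^i=1_K/|K|$ for the other two. The same holds for $V$, so there are nine forms.

The assumption on $b$ is that $\sum_{R\subset O}|b_R|^2\le|O|$ for every union $O$ of dyadic rectangles. We use two standard consequences, the Carleson embedding and the $H^1$--BMO duality estimate (see \cite{ChF,LMV1}):
\begin{equation}\label{eq:BMO}
\sum_R|b_R|^2|\av u_R|^2\lesssim\|u\|_{L^2}^2,\qquad
\sum_R|b_Rc_R|\lesssim\Big\|\Big(\sum_R|c_R|^2\frac{1_R}{|R|}\Big)^{1/2}\Big\|_{L^1}.
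\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:para}]
We may take $\lambda_1=\lambda_2=1$, and assume that $w$ is bounded and not identically zero. The series defining $\Pi_b(f_1,f_2)$ converges in $L^2$. By Fatou's lemma along a subsequence, it is enough to treat finite sums.

Let $\Omega=\{Mf_1>1\}\cup\{Mf_2>1\}$ and $\calF=\{R\in\calD:R\not\subset\Omega\}$. Theorem \ref{thm:main} controls $w(\Omega)$. By Chebyshev's inequality, it remains to show that
\begin{equation}\label{eq:pair}
|\langle\Pi_b(f_1,f_2),g\rangle|\lesssim\sum_{i=1}^2\int\Phi(|f_i|)Mw\qquad\text{whenever }|g|\le w1_{\Omega^c}.
\end{equation}
Only rectangles of $\calF$ contribute to this pairing.

\textbf{Case 1.} \emph{The function $g$ is paired with at most one cancellative factor.}
Let $\calF_k$ consist of those $R\in\calF$ for which
$$
2^k<\sup_{S\in\calD,\,S\supset R}\av w_S\le2^{k+1}.
$$
These rectangles lie in $\{Mw>2^k\}$. By \eqref{eq:same}, in the sum over $\calF_k$ we may replace $f_i$ with $u_i=P_\calF(f_i1_{\{Mw>2^k\}})$. We claim that this sum is $\lesssim2^k\|u_1\|_{L^2}\|u_2\|_{L^2}$. Given the claim, Lemma \ref{lem:good} and summation over $k$ prove \eqref{eq:pair}.

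Suppose first that $g$ appears through $\av g_R$, which is at most $2^{k+1}$ in size. If one of the $u_i$ is paired with $h_K\otimes h_V$, the claim follows from the Cauchy--Schwarz inequality and the first estimate in \eqref{eq:BMO}. Otherwise, up to symmetry, we apply the second estimate with
$$
c_R=\Big\langle u_1,h_K\otimes\frac{1_V}{|V|}\Big\rangle\Big\langle u_2,\frac{1_K}{|K|}\otimes h_V\Big\rangle.
$$
Writing $\langle\cdot,\cdot\rangle_j$ for the pairing in the $j$th variable, the resulting square function is at most
$$
\Big(\sum_K\frac{1_K}{|K|}\otimes[M_c\langle u_1,h_K\rangle_1]^2\Big)^{1/2}\Big(\sum_V[M_c\langle u_2,h_V\rangle_2]^2\otimes\frac{1_V}{|V|}\Big)^{1/2}.
$$
Its $L^1$ norm is $\lesssim\|u_1\|_{L^2}\|u_2\|_{L^2}$, as required.

If $g$ has exactly one cancellative factor, then up to symmetry the sum is at most
$$
\sum_{R\in\calF_k}|b_R\av{u_2}_R|\,\big|\av{\langle u_1,h_K\rangle_1}_V\,\langle\av g_K,h_V\rangle\big|,
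$$
where $\av g_K$ is the average in the first variable. Apply the Cauchy--Schwarz inequality. The first factor is $\lesssim\|u_2\|_{L^2}$ by \eqref{eq:BMO}. For the second, fix $K$ and use \eqref{eq:Carl} with $\Lambda=2^{k+1}$, followed by the maximal inequality. Summing over $K$ gives $\lesssim2^k\|u_1\|_{L^2}$, and the claim follows.

\textbf{Case 2.} \emph{The function $g$ is paired with $h_K\otimes h_V$.}
Put $f=|f_1|+|f_2|$ and $f^l=f1_{\{2^{l-1}<Mw\le2^l\}}$, and let $a_l=\int\Phi(f^l)$. Then $\av{f^l}_R\le2$ for $R\in\calF$, and
$$
|\langle\Pi_b(f_1,f_2),g\rangle|\le2\sum_{l\le l'}\sum_{R\in\calF}|\langle g,h_R\rangle|\av{f^l}_R\cdot|b_R|\av{f^{l'}}_R.
$$
We pair $g$ with the lower level and $b$ with the higher one. Lemma \ref{lem:Haarw} gives
$$
\sum_{R\in\calF}|\langle g,h_R\rangle|^2\av{f^l}_R^2\lesssim4^la_l.
$$
By \eqref{eq:same}, \eqref{eq:BMO} and Lemma \ref{lem:good},
$$
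\sum_{R\in\calF}|b_R|^2\av{f^{l'}}_R^2\lesssim\|P_\calF f^{l'}\|_{L^2}^2\lesssim a_{l'}.
$$
The pairing is therefore bounded by a constant times
$$
\sum_{l\le l'}2^{-(l'-l)/2}(2^la_l)^{1/2}(2^{l'}a_{l'})^{1/2}\lesssim\sum_l2^la_l\lesssim\int\Phi(f)Mw.
$$
This proves \eqref{eq:pair}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALMV} E. Airta, K. Li, H. Martikainen, E. Vuorinen, Some new weighted estimates on product spaces, Indiana Univ. Math. J. 71 (2022), 37--63.

\bibitem{BCOR} A. Barron, J. M. Conde-Alonso, Y. Ou, G. Rey, Sparse domination and the strong maximal function, Adv. Math. 345 (2019), 1--26.

\bibitem{Br} J. Brossard, R\'egularit\'e des martingales \`a deux indices et in\'egalit\'es de normes, in: Processus al\'eatoires \`a deux indices, Lecture Notes in Math. 863, Springer, 1981, 91--121.

\bibitem{ChF} S.-Y. A. Chang, R. Fefferman, A continuous version of duality of $H^1$ with BMO on the bidisc, Ann. of Math. 112 (1980), 179--201.

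\bibitem{CF} A. C\'ordoba, R. Fefferman, A geometric proof of the strong maximal theorem, Ann. of Math. 102 (1975), 95--100.

\bibitem{FS} C. Fefferman, E. M. Stein, Some maximal inequalities, Amer. J. Math. 93 (1971), 107--115.

\bibitem{HP} P. Hagelstein, I. Parissis, Solyanik estimates in harmonic analysis, Springer Proc. Math. Stat. 108 (2014), 87--103.

\bibitem{JMZ} B. Jessen, J. Marcinkiewicz, A. Zygmund, Note on the differentiability of multiple integrals, Fund. Math. 25 (1935), 217--234.

\bibitem{Le} A. K. Lerner, Failure of the linear $A_2$ bound for the strong maximal operator, arXiv:2609.14008.

\bibitem{LMV1} K. Li, H. Martikainen, E. Vuorinen, Bilinear Calder\'on--Zygmund theory on product spaces, J. Math. Pures Appl. 138 (2020), 356--412.

\bibitem{LMV2} K. Li, H. Martikainen, E. Vuorinen, Genuinely multilinear weighted estimates for singular integrals in product spaces, Adv. Math. 393 (2021), 108099.

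\bibitem{Lin} K.-C. Lin, Harmonic analysis on the bidisc, Ph.D. thesis, UCLA, 1984.

\bibitem{LP} T. Luque, I. Parissis, The endpoint Fefferman--Stein inequality for the strong maximal function, J. Funct. Anal. 266 (2014), 199--212.

\bibitem{Ma} H. Martikainen, The Zygmund conjecture and Rey's exponential integrability conjecture, arXiv:2609.23895.

\bibitem{Me} K. G. Merryfield, On the area integral, Carleson measures and $H^p$ in the polydisc, Indiana Univ. Math. J. 34 (1985), 663--685.

\bibitem{Mi} T. Mitsis, The weighted weak type inequality for the strong maximal function, J. Fourier Anal. Appl. 12 (2006), 645--652.

\bibitem{OR} S. Ombrosi, G. Rey, Improved weighted bounds for the strong maximal function, arXiv:2609.17246.

\bibitem{Pe} C. P\'erez, A remark on weighted inequalities for general maximal operators, Proc. Amer. Math. Soc. 119 (1993), 1121--1126.

\bibitem{RT} M. C. Reguera, C. Thiele, The Hilbert transform does not map $L^1(Mw)$ to $L^{1,\infty}(w)$, Math. Res. Lett. 19 (2012), 1--7.

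\bibitem{Re} G. Rey, Merryfield's inequality for multiparameter martingales, arXiv:2506.02974.

\bibitem{ST} H. Saito, H. Tanaka, The Fefferman--Stein type inequalities for strong and directional maximal operators in the plane, arXiv:1610.03186.

\bibitem{Ta} H. Tanaka, The Fefferman--Stein type inequality for strong maximal operator in the higher dimensions, arXiv:1611.01252.

\bibitem{Wo} J. T. Workman, End-point estimates and multi-parameter paraproducts on higher dimensional tori, Rev. Mat. Iberoam. 26 (2010), 591--610.

\end{thebibliography}

\end{document}
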